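\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\title[Solitons for large data in ZK]{Rigidity and emergence of solitons for large data in the Zakharov--Kuznetsov equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Zakharov--Kuznetsov equation in dimensions two and three, for data of any size in the energy space. We prove that a solution which is compact up to translations and travels to the right is a soliton. We also prove that every solution which carries mass to the right at a linear rate converges weakly to a soliton along a sequence of times and translations. No closeness to a soliton is assumed, and no numerical input is used. A virial identity at the $L^1$ level forces localized solutions to move along a straight line at constant speed. In the moving frame, all nonzero time frequencies are then eliminated by analytic continuation along the dispersion relation.
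\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Setting}
We study the \emph{Zakharov--Kuznetsov equation} (ZK)
\begin{equation}\label{ZK}
\partial_tu+\partial_x(\Delta u+u^2)=0,
\end{equation}
where $u=u(t,z)\in\R$, $z=(x,y)\in\R\times\R^{d-1}$ and $d\in\{2,3\}$. It was introduced in \cite{ZK} as a model of ion-acoustic waves in a strongly magnetized plasma. It extends the Korteweg--de Vries equation (KdV) to higher dimensions, but it is not known to be integrable. The Cauchy problem is globally well-posed in $H^1(\R^d)$, by Faminskii \cite{Fam} for $d=2$ and by Herr and Kinoshita \cite{HK} for $d=3$. The solutions conserve mass and energy,
\[
M(u)=\int u^2,\qquad E(u)=\int\Big(\frac12|\nabla u|^2-\frac13u^3\Big),
\]
and are therefore bounded in $H^1$.

Let $Q$ be the positive radial $H^1$ solution of $-\Delta Q+Q=Q^2$, and put $Q_c=cQ(\sqrt c\,\cdot)$. The \emph{solitons} are the solutions
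\[
u(t,z)=Q_c(z-z_0-cte_1),\qquad c>0,\quad z_0\in\R^d,\quad e_1=(1,0).
\]
They are orbitally stable \cite{dB}. Their asymptotic stability was proved by C\^ote, Mu\~noz, Pilod and Simpson \cite{CMPS} for $d=2$, and by Farah, Holmer, Roudenko and Yang \cite{FHRY} for $d=3$. Both works follow the program of Martel and Merle \cite{MM}. Its central step is a Liouville theorem: a localized solution \emph{that remains close to a soliton} is a soliton. For ZK, this step depends on spectral information checked numerically.

\medskip

For general data, simulations suggest that the solution splits into solitons and radiation \cite{KRS}. On the rigorous side, Mendez, Mu\~noz, Poblete and Pozo \cite{MMPP1} proved sequential decay of large solutions in regions that contain no solitons. To our knowledge, nothing identifies what a large solution looks like in the soliton region $x\sim t$. The basic obstacle is the Liouville problem without the closeness assumption: could a localized solution travel to the right forever while changing its shape?

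\subsection{New results}
Our first result answers this question.

\begin{thm}\label{T1}
Let $u$ be the solution of \eqref{ZK} with data $u_0\in H^1(\R^d)$, $u_0\ne0$. Assume that one of the following holds for some function $z(t)=(x(t),y(t))$.
\begin{enumerate}
\item[(i)] The set $\{u(t,\cdot+z(t)):t\ge0\}$ is precompact in $H^1$, and $\limsup_{t\to+\infty}x(t)/t>0$.
\item[(ii)] The set $\{u(t,\cdot+z(t)):t\in\R\}$ is precompact in $L^2$, and there are $\beta,C>0$ such that $x(t)-x(s)\ge\beta(t-s)-C$ for all $t\ge s$.
\end{enumerate}
Then $u$ is a soliton.
\end{thm}

The second result applies to every solution in the energy space.

\begin{thm}\label{T2}
Let $u$ be the solution of \eqref{ZK} with data $u_0\in H^1(\R^d)$, and let $\beta>0$. Then either
\begin{equation}\label{decay}
\lim_{t\to+\infty}\int_{x>\beta t}u^2(t,z)\dd z=0,
\end{equation}
or there are $c\ge\beta$, $t_n\to+\infty$ and $z_n=(x_n,y_n)$, with $\liminf x_n/t_n\ge\beta$, such that
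\[
u(t_n,\cdot+z_n)\rightharpoonup Q_c\qquad\text{weakly in }H^1(\R^d).
\]
\end{thm}

We record two consequences. The first excludes breathers that move to the right, with or without a transverse drift.

\begin{cor}\label{C1}
Let $u\not\equiv0$ be an $H^1$ solution such that $u(t+T,z)=u(t,z-z_*)$ for all $(t,z)$, where $T>0$ and $z_*\cdot e_1>0$. Then $u$ is a soliton.
\end{cor}

The second says that no mass travels faster than the soliton having the mass of the whole solution. The soliton itself shows that the bound is sharp.

\begin{cor}\label{C2}
For every $u_0\in H^1(\R^d)$, \eqref{decay} holds for all $\beta>\big(M(u_0)/M(Q)\big)^{2/(4-d)}$.
\end{cor}

\subsection{Solitons and breathers}
For KdV, the analogue of Theorem \ref{T1}(ii) is known, and it relies on inverse scattering \cite{ES,LM}. For the modified KdV equation it is false, because there are breathers moving to the right. For non-integrable generalized KdV equations, we know of such a theorem only near a soliton \cite{MM}. Our argument uses the transverse variable in an essential way, and it gives nothing for $d=1$.

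\begin{rem}
We do not prove the full soliton resolution conjecture. Theorem \ref{T2} produces one soliton along one sequence of times. We also do not classify the compact solutions with $\limsup x(t)/t\le0$. Those that stay in a slowly growing region around the origin are excluded by \cite{MMPP1}. The case of motion to the left remains open.
\end{rem}

\subsection{Idea of proofs}
The starting point is the $L^1$ virial method of Mu\~noz and Ponce \cite{MP}, as developed for large data in several dimensions by Mendez, Mu\~noz, Poblete and Pozo for ZK \cite{MMPP1} and for the Kadomtsev--Petviashvili equations \cite{MMPP2}. Its principle is that, for a quadratic nonlinearity, a functional \emph{linear} in $u$ has the mass density as its flux, whatever the size of $u$. In those works the functional is truncated at growing scales, and it yields decay away from the solitons. We use it inside the soliton region. For a localized solution,
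\[
\frac{d}{dt}\int u=0,\qquad \frac{d}{dt}\int zu=M(u)\,e_1 .
\]
The right-hand side is a nonzero constant. It follows that $z(t)=cte_1+O(1)$, with $c=M(u)/\int u$.

\medskip

This gives a Galilean frame in which the solution stays localized for all times, so we can decompose it into time frequencies $\omega$. In that frame, the free waves of frequency $\omega$ lie on
\[
\Gamma=\{\zeta=(\xi,\zeta')\in\mathbb C^d:\ \xi(c+\zeta\cdot\zeta)=\omega\}.
\]
A localized solution does not radiate, so the Fourier transform of its source term vanishes at the real points of $\Gamma$. The tail of the solution is governed by the complex points. For $\omega=0$ the set $\Gamma$ is reducible, which leaves room for the tail of $Q_c$. For $\omega\ne0$ we connect the relevant complex points to the real ones, and the tail must vanish. The decay of the time derivative then improves indefinitely, and it is zero.

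The use of irreducibility in Rellich-type theorems goes back to Tr\`eves \cite{Tr}; see also \cite{Hor,KV}. Here we need an estimate that is uniform in $\omega$, with a source that decays only at a finite exponential rate. We obtain it along one special direction, which is an axis of the symmetrized form of ZK used in \cite{GH}.

\medskip

For Theorem \ref{T2} we must first find a localized solution among the limits of $u$. We minimize the mass, in the spirit of Kenig and Merle \cite{KM}, among limits that move fast on average. A selection of times, similar to the Pliss lemma in dynamical systems, allows us to apply the monotonicity argument of \cite{MM,LM,CMPS}. This gives exponential decay, but not uniformly in time. The $L^1$ virial identity supplies the missing uniformity.

\subsection*{Organization of this paper}
Section \ref{S2} collects the preliminary tools. Section \ref{S3} contains the $L^1$ virial argument. Section \ref{S4} proves the weighted estimate at nonzero frequencies, and Section \ref{S5} uses it to classify uniformly localized solutions. Section \ref{S6} extracts such a solution from an arbitrary one. The main results are proved in Section \ref{S7}.

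\section{Preliminaries}\label{S2}

\subsection{Solitons}
We use two classical facts \cite{GNN,Kw,We,CL}.
\begin{enumerate}
\item[(Q1)] A nonzero solution $W\in H^1$ of $-\Delta W+cW=W^2$, $c>0$, is a translate of $Q_c$. (It is positive, since $W=(c-\Delta)^{-1}W^2$.)
\item[(Q2)] The translates of $Q_c$ are the only minimizers of $E$ among real $H^1$ functions of mass $M(Q_c)=c^{(4-d)/2}M(Q)$.
\end{enumerate}

\subsection{Weak solutions and the Kato identity}
A \emph{weak solution of size $A$} is a distributional solution $v$ of \eqref{ZK} on a time interval, with $\|v\|_{L^\infty_tH^1}\le A$. We take its weakly continuous representative. Since $\partial_tv$ is bounded in $H^{-2}$, any sequence of weak solutions of size $A$ has a subsequence converging in $C_{loc}(L^2_{loc})$ to a weak solution of size $A$. The word \emph{limit} will refer to this convergence. At each time it implies convergence in $L^3_{loc}$ and weak convergence in $H^1$. The equation is invariant under
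\begin{equation}\label{sym}
v(t,x,y)\mapsto v(-t,-x,y).
\end{equation}

Define the mass flux in the $x$ direction by
\[
j(v)=-3(\partial_xv)^2-|\nabla_yv|^2+\frac43v^3,\qquad J(v)=\int j(v).
\]
If $a(t,z)$ is smooth and bounded, with bounded derivatives, every weak solution satisfies the Kato identity
\begin{equation}\label{kato}
\frac d{dt}\int av^2=\int(\partial_ta+\partial_x\Delta a)v^2+\int j(v)\,\partial_xa-2\int\partial_xv\,\nabla_ya\cdot\nabla_yv .
\end{equation}
To see this, mollify the equation in $z$, multiply by $2a$ times the mollified solution, and integrate by parts. Every term passes to the limit, because $v\in L^\infty_t(H^1\cap L^3)$ and $\partial_x(v^2)\in L^\infty_tL^{3/2}$. In particular, weak solutions conserve mass and are continuous in $L^2$.

The Gagliardo--Nirenberg and Sobolev inequalities give, for every unit cube $B$,
\begin{equation}\label{GN}
J(v)\le CM(v)^{1+\frac2{4-d}},\qquad \int_B|v|^3\le C\|v\|_{L^2(B)}\|v\|_{H^1(B)}^2 .
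\end{equation}

\subsection{Weighted functions and exponential decay}
Fix a smooth $\chi$ with $\chi=0$ on $(-\infty,1]$, $\chi=1$ on $[3,\infty)$ and $0\le\chi'\le1$. Taking $a=\chi((|y|-R)/\rho)$ in \eqref{kato}, we get for $R\ge0$ and $\rho\ge1$
\begin{equation}\label{speed}
\int_{|y|>R+3\rho}v^2(t)\le\int_{|y|>R}v^2(0)+\frac{C_A|t|}{\rho}.
\end{equation}
The next lemma is a form of the oblique monotonicity argument of \cite{CMPS}.

\begin{lem}\label{Ldecay}
For every $\beta>0$ there is $\ve_\beta>0$ with the following property. Let $v\ne0$ be a weak solution of size $A$ on $\R$. Let $L,\Lambda\ge1$ and
\[
\mathcal R(t)=\{z:\ x\sgn t\ge\beta|t|-L,\ |y|\le L+\Lambda|t|\}.
\]
Assume that
\begin{enumerate}
\item[(a)] for all $t\ne0$, the mass of $v(t)$ outside $\mathcal R(t)$ is at most $\min(\ve_\beta,M(v)/2)$;
\item[(b)] for every $\ve>0$ there are $R>0$ and a set of times, unbounded above and below, at which some ball of radius $R$ contains all but $\ve$ of the mass.
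\end{enumerate}
Then $\int e^{\delta|z|}v^2(0)\le C$, where $\delta=\delta(\beta,\Lambda)>0$ and $C=C(A,\beta,\Lambda,L)$.
\end{lem}

\begin{proof}
Let $\theta\in\R^{d-1}$ with $|\theta|\le\theta_0:=\min(1,\beta/(2\Lambda))$, and put $\ell=x+\theta\cdot y$. For $t<0$ we have $\mathcal R(t)\subset\{\ell\le\beta t/2+2L\}$. Let $\psi(s)=(1+e^{-s})^{-1}$, so that $|\psi''|,|\psi'''|\le\psi'\le e^{-|s|}$. For $r\ge0$ set
\[
a=\psi\big(\delta_0(\ell-\beta t/4-2L-r)\big),\qquad\delta_0=\min(1,\sqrt\beta/4).
\]
Since $3p^2+q^2-2pq\ge\frac12(p^2+q^2)$, identity \eqref{kato} gives
\[
\frac d{dt}\int av^2\le\delta_0\int\psi'\Big(-\frac12|\nabla v|^2-\frac\beta8v^2+\frac43|v|^3\Big).
\]
Split $\R^d$ into unit cubes. On each of them $\psi'$ varies by a bounded factor. On the cubes contained in $\{\ell>\beta t/2+2L\}$, the cubic term is absorbed by (a) and \eqref{GN}, provided $\ve_\beta$ is small. On the other cubes, $\psi'\le Ce^{-\delta_0(r+\beta|t|/4)}$. Hence
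\[
\int a(0)v^2(0)\le Ce^{-\delta_0r}+\liminf_{t\to-\infty}\int a(t)v^2(t).
\]
If $\ve<M(v)/2$, the balls in (b) meet $\mathcal R(t)$, so $a$ tends to zero on them as $t\to-\infty$. The liminf is thus zero, and the mass of $v(0)$ in $\{\ell>2L+r\}$ is $O(e^{-\delta_0r})$. By \eqref{sym}, the same holds with $-x+\theta\cdot y$ in place of $\ell$. We conclude by letting $\theta$ run over $\pm\theta_0$ times the coordinate vectors.
\end{proof}

\subsection{The flux of a sequence of solutions}
An upper bound on the mean speed of all the limits of a sequence is inherited by the sequence.

\begin{lem}\label{Lflux}
Let $\tau>0$ and $\lambda\ge0$. Let $v_n$ be weak solutions of size $A$ on $[0,\tau]$, and let $b_n:[0,\tau]\times\R^d\to[0,1]$ have Lipschitz constants tending to $0$. Assume that
\[
\int_0^\tau\big(J(w)-\lambda M(w)\big)\dd t\le0
\]
whenever $w$ is the limit of a subsequence of $v_n(\cdot,\cdot+z_n)$ along which $b_n(0,z_n)>0$. Then
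\[
\limsup_{n\to\infty}\int_0^\tau\!\!\int b_n\big(j(v_n)-\lambda v_n^2\big)\dd z\dd t\le0 .
\]
\end{lem}

\begin{proof}
We may assume that the limsup is a limit. Fix $\ve>0$. Passing to subsequences, choose successively sequences $z_n^1,z_n^2,\dots$, with mutual distances tending to infinity, such that $v_n(\cdot,\cdot+z_n^k)$ has a limit $w^k$ with $M(w^k)\ge\ve^2$ and $b_n(0,z_n^k)\to b^k$. Since $\sum M(w^k)\le A^2$, after finitely many steps no further sequence can be found.

Fix $t$. Let $\ve_{n,R}$ be the supremum of $\|v_n(t)\|_{L^2(B)}$ over the unit cubes $B$ that are not contained in $\bigcup_kB(z_n^k,R)$. Then $\lim_{R\to\infty}\limsup_n\ve_{n,R}\le\ve$. Otherwise we could extract one more sequence, since limits conserve mass.

Outside the balls $B(z_n^k,R)$, we drop the negative terms and use \eqref{GN}. Inside them, we use weak lower semicontinuity and convergence in $L^3_{loc}$. Letting $n\to\infty$ and then $R\to\infty$, we obtain
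\[
\limsup_n\int b_n\big(j(v_n)-\lambda v_n^2\big)(t)\le\sum_kb^k\big(J(w^k(t))-\lambda M(w^k)\big)+CA^2\ve .
\]
Integrate in $t$, use Fatou's lemma and the hypothesis, and let $\ve\to0$.
\end{proof}

\subsection{Slow intervals and good times}
Let $D:\R\to\R$ be $C_0$-Lipschitz. An open interval $(t_1,t_2)$ is \emph{$(\eta,K)$-slow} if
\[
D(t_2)-D(t_1)<-\eta(t_2-t_1)-K.
\]
A time $t_0$ is \emph{$(\eta,K)$-good} if it belongs to no such interval. By continuity, the opposite inequality then holds whenever $t_1\le t_0\le t_2$. If $t_0$ is $(\eta,K)$-good, then any $t$ is $(\eta,K+(C_0+\eta)|t-t_0|)$-good.

\begin{lem}\label{Lcover}
Let $\eta,\eta',\tau>0$ and $K=C_0\tau$. Assume that $D(t+\tau)-D(t)\le\eta'\tau$ for all $t$. If $O\subset[a,b]$ is a union of $(\eta,K)$-slow intervals, then
\[
\eta|O|\le2\big(\eta'(b-a)+D(a)-D(b)+K\big).
\]
\end{lem}

\begin{proof}
The function $f(t)=\eta'-\tau^{-1}(D(t+\tau)-D(t))$ is nonnegative, and
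\[
\Big|\int_{t_1}^{t_2}f-\eta'(t_2-t_1)+D(t_2)-D(t_1)\Big|\le K\qquad(t_1<t_2).
\]
So the mean of $f$ on a slow interval exceeds $\eta$. A compact subset of $O$ is covered by finitely many of the slow intervals, which can be chosen so that no point lies in more than two. Hence $\eta|O|\le2\int_a^bf$.
\end{proof}

\section{The $L^1$ virial identity and straight motion}\label{S3}

\begin{prop}\label{Pvirial}
Let $v\ne0$ be a weak solution on $\R$, and let $\delta>0$. Assume that there are points $z(t)=(x(t),y(t))$ such that
\[
N(t)=\int e^{\delta|z-z(t)|}v^2(t,z)\dd z
\]
is locally bounded in $t$, and bounded on an unbounded set $G\subset\R$. Then $I=\int v$ is a nonzero constant, and for $t\in G$,
\begin{equation}\label{line}
z(t)=\frac{M(v)}{I}\,te_1+O(1),\qquad x(t)=\int_0^t\frac{J(v)}{M(v)}\dd s+O(1).
\end{equation}
\end{prop}

\begin{proof}
Since $v\in C(\R;L^2)$ has constant positive mass, $z(t)$ is locally bounded. Hence so is $\int e^{\delta|z|}v^2(t)$. For test functions $\varphi(z)$, the equation reads
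\[
\frac d{dt}\int\varphi v=\int v\,\partial_x\Delta\varphi+\int v^2\,\partial_x\varphi .
\]
The exponential decay allows us to take $\varphi=1$ and $\varphi=z$, by truncation. Thus $I$ is constant, and $\mathcal I(t)=\int zv$ satisfies
\[
\mathcal I(t)=\mathcal I(0)+M(v)\,te_1 .
\]
For $t\in G$, the Cauchy--Schwarz inequality gives $\mathcal I(t)=Iz(t)+O(1)$. As $G$ is unbounded and $M(v)>0$, we get $I\ne0$ and the first formula.

Next take $a=\rho\tanh(x/\rho)$ in \eqref{kato} and let $\rho\to\infty$. This gives $\frac d{dt}\int xv^2=J(v)$. The second formula follows, since $\int xv^2=M(v)x(t)+O(1)$ on $G$.
\end{proof}

\section{A weighted estimate at nonzero frequencies}\label{S4}

\subsection{Preliminaries}
Fix $c>0$ and put $\gamma=\sqrt c/5$. Consider the unit vectors $e_\pm=(\frac12,\pm\frac{\sqrt3}2,0)$ and $e_3=(0,0,1)$, and write $z_\pm=e_\pm\cdot z$ and $z_3=e_3\cdot z$. When $d=2$, third components are omitted throughout.

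\begin{prop}\label{Pres}
Let $\omega\in\R\setminus\{0\}$. Let $f,F$ be complex-valued functions with $e^{\gamma|z|}f\in L^2$ and $e^{8\gamma|z|}F\in L^2$, such that
\begin{equation}\label{mode}
i\omega f+\partial_x(\Delta f-cf+F)=0
\end{equation}
in the sense of distributions. Then, for all $\lambda\ge2\gamma$,
\begin{equation}\label{res}
\|e^{\lambda z_+}f\|_{L^2}\le C\lambda^{-1/2}\,\|e^{\lambda z_++3\gamma|z|}F\|_{L^2},
\end{equation}
where $C$ depends only on $c$.
\end{prop}

It is part of the statement that the left-hand side is finite whenever the right-hand side is. We assume the latter from now on.

Let $\widehat F(\zeta)=\int e^{-i\zeta\cdot z}F\dd z$. By H\"older's inequality, $\widehat F$ is holomorphic in the tube $\mathcal T=\{\im\zeta\in\Omega\}$, where $\Omega$ is the convex hull of the open balls $B(0,8\gamma)$ and $B(\lambda e_+,3\gamma)$. For $\zeta=(\xi,\zeta')$ with $|\im\zeta|<\gamma$, equation \eqref{mode} becomes
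\begin{equation}\label{symbol}
(P(\zeta)-\omega)\widehat f=\xi\widehat F,\qquad P(\zeta)=\xi(c+\zeta\cdot\zeta).
\end{equation}
We use the coordinates $\zeta=\xi_1e_++\xi_2e_-+\xi_3e_3$, dual to $(z_+,z_-,z_3)$. Then $2\xi=\xi_1+\xi_2$ and $\zeta\cdot\zeta=\xi_1^2-\xi_1\xi_2+\xi_2^2+\xi_3^2$, so that
\[
2P=p_b(\xi_1)+p_b(\xi_2),\qquad p_b(s)=s^3+bs,\qquad b=c+\xi_3^2 .
\]
For real $(\xi_2,\xi_3)$, let $r$ be the unique real number such that
\begin{equation}\label{rdef}
p_b(r)+p_b(\xi_2)=2\omega .
\end{equation}
Then
\begin{equation}\label{roots}
2(P-\omega)=(\xi_1-r)(\xi_1-r_+)(\xi_1-r_-),\qquad r_\pm=-\frac r2\pm ih,\quad h=\Big(b+\frac34r^2\Big)^{1/2}.
\end{equation}

\subsection{Analytic continuation}

\begin{lem}\label{Lvanish}
If $\xi_2,\xi_3$ are real and $h<\lambda+3\gamma$, then $\widehat F$ vanishes at the point with coordinates $(r_+,\xi_2,\xi_3)$.
\end{lem}

\begin{proof}
\emph{Step 1.} Let $\Gamma=\{P=\omega\}\subset\mathbb C^d$. On $\Gamma$ we have $\xi\ne0$. As $\nabla P=(c+3\xi^2+\zeta'\cdot\zeta',2\xi\zeta')$, a critical point of $P$ on $\Gamma$ would have $\zeta'=0$ and $\xi=\pm i\sqrt{c/3}$. But $P$ is purely imaginary there. So $\Gamma$ is a complex manifold.

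By \eqref{symbol}, $\widehat F=0$ at the real points of $\Gamma$. Near such a point $\partial_\xi P\ne0$, and $\Gamma$ is a holomorphic graph $\xi=\xi(\zeta')$ with $\xi(\zeta')$ real for real $\zeta'$. Hence $\widehat F$ vanishes on an open piece of $\Gamma$. It therefore vanishes on every connected component of $\Gamma\cap\mathcal T$ that contains a real point.

\smallskip
\emph{Step 2.} Let $q_0\in\R$ solve $p_c(q_0)=2\omega$. We join the real point $(0,q_0,0)$ to $(i\sqrt c,q_0,0)$ inside $\Gamma\cap\mathcal T$. The critical values of $p_c$ are purely imaginary and $\omega\ne0$, so there is a continuous $q(s)$ with
\[
p_c(q(s))=2\omega-is(c-s^2),\qquad q(0)=q_0,\qquad0\le s\le\sqrt c .
\]
Since $p_c(is)=is(c-s^2)$, the path $(is,q(s),0)$ lies in $\Gamma$. Writing $q=q_1+iq_2$, we have
\[
|q_2|\,\big|3q_1^2+c-q_2^2\big|=s(c-s^2)\le\frac{2c}3\sqrt{\frac c3}.
\]
If $|q_2|=\sqrt{c/3}$, this forces $q_1=0$. Then $p_c(q)$ is purely imaginary, which is false. So $|q_2|<\sqrt{c/3}$ along the whole path, and
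\[
|\im\zeta|<(1+3^{-1/2})\sqrt c<8\gamma .
\]
The path thus lies in $\mathcal T$. At $s=\sqrt c$ we get $q_2=0$, and hence $q(\sqrt c)=q_0$.

\smallskip
\emph{Step 3.} By \eqref{rdef}, $\xi_2$ is a continuous function of $(r,\xi_3)\in\R^{d-1}$. The points in the statement lie in $\Gamma\cap\mathcal T$, and they are parametrized continuously by the convex set
\[
\tfrac34r^2+\xi_3^2<(\lambda+3\gamma)^2-c .
\]
If this set is not empty, it contains $r=\xi_3=0$, which corresponds to $(i\sqrt c,q_0,0)$. The claim follows from Steps 1 and 2.
\end{proof}

\subsection{Proof of Proposition \ref{Pres}}
Let $\tilde f,\tilde F$ be the partial Fourier transforms in $(z_-,z_3)$, and fix real $(\xi_2,\xi_3)$. The functions $e^{\mu z_+}\tilde F$ are bounded in $L^2(\mathrm dz_+)$ for $0\le\mu\le\lambda+2\gamma$. By \eqref{symbol} and \eqref{roots}, for $0<\im\xi_1<\gamma$,
\[
\widehat f=m\widehat F,\qquad m(\xi_1)=\frac{\xi_1+\xi_2}{(\xi_1-r)(\xi_1-r_+)(\xi_1-r_-)} .
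\]
By Lemma \ref{Lvanish}, $m\widehat F$ is holomorphic in $0<\im\xi_1<\lambda+3\gamma$. In the strip $\gamma/2\le\im\xi_1\le\lambda+2\gamma$, the function $m$ is bounded outside any neighborhood of $r_+$. Hence $m\widehat F$ has uniformly bounded $L^2$ norms on the horizontal lines of this strip. By the Paley--Wiener theorem, for $\gamma\le\mu\le\lambda+\gamma$,
\begin{equation}\label{PW}
\|e^{\mu z_+}\tilde f\|_{L^2(\mathrm dz_+)}\le\sup_{\im\xi_1=\mu}|m|\;\|e^{\mu z_+}\tilde F\|_{L^2(\mathrm dz_+)} .
\end{equation}

Suppose that $\im\xi_1=\mu\ge\gamma$ and $|\mu-h|\ge\gamma/2$. Then $|\xi_1-r_-|\ge\mu+h$. Both $|\xi_1-r|$ and $|\xi_1-r_+|$ are at least $\gamma/2$, and the larger one is at least $\max(\mu,|\mu-h|)\ge(\mu+h)/3$. Also, $|\xi_1+\xi_2|\le|\xi_1-r|+2h+|\xi_2|$. Consequently,
\[
|m|\le C\Big(\frac1{\mu+h}+\frac{|\xi_2|}{(\mu+h)^2}\Big).
\]
If $|\lambda-h|\ge\gamma/2$, we use \eqref{PW} with $\mu=\lambda$. Otherwise we use it with $\mu=\lambda\pm\gamma$, together with $e^{\lambda z_+}\le e^{(\lambda-\gamma)z_+}+e^{(\lambda+\gamma)z_+}$. In both cases,
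\begin{equation}\label{fiber}
\|e^{\lambda z_+}\tilde f\|_{L^2(\mathrm dz_+)}\le C\Big(\frac1\lambda+\frac{|\xi_2|}{(\lambda+h)^2}\Big)\|e^{\lambda z_++\gamma|z_+|}\tilde F\|_{L^2(\mathrm dz_+)} .
\end{equation}

We square \eqref{fiber} and integrate in $(\xi_2,\xi_3)$. The term $1/\lambda$ is handled by Plancherel's theorem. For the other term, fix $\xi_3$. By \eqref{rdef}, $(3\xi_2^2+b)\,\mathrm d\xi_2=-(3r^2+b)\,\mathrm dr$. Since $3r^2+b\le4h^2$ and $h\ge|r|/2$,
\[
\int_\R\frac{\xi_2^2}{(\lambda+h)^4}\dd\xi_2\le\frac43\int_\R\frac{\mathrm dr}{(\lambda+|r|/2)^2}\le\frac C\lambda .
\]
Moreover, by the Minkowski and Cauchy--Schwarz inequalities in $z_-$,
\[
\sup_{\xi_2}\|e^{\lambda z_++\gamma|z_+|}\tilde F\|_{L^2(\mathrm dz_+)}\le C\|e^{\lambda z_++\gamma|z_+|+\gamma|z_-|}\mathcal F_{z_3}F\|_{L^2(\mathrm dz_+\mathrm dz_-)} .
\]
Plancherel's theorem in $z_3$ now gives \eqref{res}. \qed

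\section{Rigidity of uniformly localized solutions}\label{S5}

\begin{prop}\label{Prigid}
Let $v\ne0$ be a weak solution on $\R$. Assume that, for some $c,\delta>0$,
\begin{equation}\label{unif}
\sup_{t\in\R}\int e^{\delta|z-cte_1|}v^2(t,z)\dd z<\infty .
\end{equation}
Then $v(t,z)=Q_c(z-z_0-cte_1)$ for some $z_0\in\R^d$.
\end{prop}

Throughout this section we work with $U(t,z)=v(t,z+cte_1)$, which solves
\begin{equation}\label{frame}
\partial_tU+\partial_x(\Delta U-cU+U^2)=0 .
\end{equation}

\subsection{Smoothness and rate of decay}
Proposition \ref{Pres} requires a definite rate of decay. We obtain it from the smoothing of the linear flow in exponentially weighted spaces, as in \cite{PW}.

\begin{lem}\label{Lsmooth}
The function $U$ is smooth. Each of its derivatives in $(t,z)$ is $O(e^{-0.85\sqrt c\,|z|})$, uniformly in $t$.
\end{lem}

\begin{proof}
Let $\alpha=(\alpha_1,\alpha')\in\R^d$ satisfy $|\alpha'|<\sqrt3\,\alpha_1$ and $|\alpha|<\sqrt c$. For real $\zeta$,
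\[
\im P(\zeta+i\alpha)=\alpha_1(c-|\alpha|^2)+\alpha_1(3\xi^2+|\zeta'|^2)+2\xi\,\zeta'\cdot\alpha'\ge2\kappa(1+|\zeta|^2),
\]
with $\kappa=\kappa(\alpha)>0$. The linear group $S(t)$ of \eqref{frame} has symbol $e^{itP}$. Shifting the contour gives, for $t>0$ and $k\ge0$,
\begin{equation}\label{semi}
\|e^{\alpha\cdot z}S(t)f\|_{H^{s+k}}\le Ct^{-k/2}e^{-\kappa t}\|e^{\alpha\cdot z}f\|_{H^s}.
\end{equation}
Take $|\alpha|$ small. By \eqref{unif} and \eqref{semi}, $S(t-t')U(t')\to0$ in $L^2_{loc}$ as $t'\to-\infty$. Therefore
\begin{equation}\label{duh}
U(t)=-\int_{-\infty}^tS(t-t')\,\partial_x(U^2)(t')\dd t' .
\end{equation}
Interpolating on unit cubes between \eqref{unif} and the $H^1$ bound, we also have $e^{\alpha\cdot z}U\in L^\infty_tH^{9/10}$ for small $|\alpha|$.

For $s\ge9/10$ and $d\le3$, the product of two $H^s$ functions lies in $H^{s-2/3}$. Since $e^{\alpha\cdot z}U^2=(e^{\alpha\cdot z/2}U)^2$, formula \eqref{duh} and estimate \eqref{semi} with $k=11/6$ show, for every $\alpha$ as at the start of the proof, that
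\[
e^{\alpha\cdot z/2}U\in L^\infty_tH^s\quad\Longrightarrow\quad e^{\alpha\cdot z}U\in L^\infty_tH^{s+1/6}.
\]
Starting from $2^{-n}\alpha$ with $n$ large, we get $e^{\alpha\cdot z}U\in L^\infty_tH^s$ for all $s$. By \eqref{sym}, the same holds with $-\alpha_1$ in place of $\alpha_1$.

Every direction lies within $30^\circ$ of the closed cone $|\alpha'|\le\sqrt3|\alpha_1|$, and $\cos30^\circ>0.85$. So finitely many of these vectors $\alpha$ satisfy $\max_\alpha\alpha\cdot z\ge0.85\sqrt c\,|z|$ for all $z$. Sobolev embedding gives the bound on the space derivatives, and \eqref{frame} gives it for the others.
\end{proof}

\subsection{Proof of Proposition \ref{Prigid}}
Since $U$ does not decay in time, we use a stationary process in place of the Fourier transform in $t$.

Let $\mathcal X$ be the closure in $C^\infty(\R^{1+d})$ of the time translates of $U$. By Lemma \ref{Lsmooth}, $\mathcal X$ is a compact metrizable space. Its elements solve \eqref{frame}, obey the bounds of that lemma, and have the same mass and energy as $U$. Time translation is a continuous flow on $\mathcal X$, so it has an invariant probability measure $\mathbb P$ by the Krylov--Bogoliubov theorem. It induces a strongly continuous unitary group on the separable space $L^2(\mathbb P)$, with generator $\mathcal D$.

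For $z\in\R^d$, define three functions of $\phi\in\mathcal X$:
\[
\mathbf U(z)=\phi(0,z),\qquad\mathbf f(z)=\partial_t\phi(0,z),\qquad\mathbf F(z)=2\mathbf U(z)\mathbf f(z).
\]
They are smooth in $z$, with values in the domain of $\mathcal D$. Differentiating \eqref{frame} in time gives
\[
\mathcal D\mathbf U=\mathbf f,\qquad\mathcal D\mathbf f+\partial_x(\Delta\mathbf f-c\mathbf f+\mathbf F)=0 .
\]
By the spectral theorem, a unitary map from $L^2(\mathbb P)$ onto some $L^2(\Theta,\nu)$, with $\nu$ finite, turns $\mathcal D$ into multiplication by $i\omega(\vartheta)$, with $\omega$ real. Let $f_\vartheta(z)$ and $F_\vartheta(z)$ be the images of $\mathbf f(z)$ and $\mathbf F(z)$. This map acts at each fixed $z$, so it preserves all $L^2$ norms with weights depending on $z$.

Recall that $0.85\sqrt c=4.25\gamma$. By Lemma \ref{Lsmooth} and Fubini's theorem, $e^{\gamma|z|}f_\vartheta$ and $e^{8\gamma|z|}F_\vartheta$ belong to $L^2(\R^d)$ for almost every $\vartheta$. Testing against a countable dense family, we see that they solve \eqref{mode} with $\omega=\omega(\vartheta)$ for almost every $\vartheta$. Since $\mathbf f=\mathcal D\mathbf U$, we have $f_\vartheta=0$ almost everywhere on $\{\omega=0\}$. Thus \eqref{res} holds for almost every $\vartheta$.

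Put $N(\lambda)=\|e^{\lambda z_+}\mathbf f\|_{L^2(\mathbb P\otimes\mathrm dz)}$. We integrate the square of \eqref{res} in $\vartheta$, and use the pointwise bound $|\mathbf F|\le Ce^{-4\gamma|z|}|\mathbf f|$. For $\lambda\ge2\gamma$, this gives
\[
N(\lambda)\le C\lambda^{-1/2}\|e^{\lambda z_+-\gamma|z|}\mathbf f\|_{L^2(\mathbb P\otimes\mathrm dz)}\le C\lambda^{-1/2}\min\big(N(\lambda-\gamma),N(\lambda)\big).
\]
As $N(\gamma)<\infty$, induction shows that $N(k\gamma)<\infty$ for every integer $k\ge1$. For large $k$, the same inequality forces $N(k\gamma)=0$.

Hence some $\phi\in\mathcal X$ has $\partial_t\phi(0,\cdot)=0$. The function $W=\phi(0,\cdot)$ is nonzero, decays, and solves $\partial_x(\Delta W-cW+W^2)=0$. By (Q1), it is a translate of $Q_c$. So $U$ has the mass and energy of $Q_c$, and by (Q2) each $U(t)$ is a translate of $Q_c$. Equation \eqref{frame} then gives $\partial_tU=0$. \qed

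\section{Extraction of a uniformly localized solution}\label{S6}

\subsection{Preliminaries}
Let $u$ be a weak solution of size $A$ on $[0,\infty)$. Assume that \eqref{decay} fails for some $\beta>0$, and fix $\sigma\in(0,\beta)$. Let $\HH$ be the set of all limits of $u(t_n+\cdot,z_n+\cdot)$ with
\[
t_n\to+\infty,\qquad\liminf x_n/t_n\ge\sigma .
\]
Its elements are weak solutions of size $A$ on $\R$. The set $\HH$ is invariant under space-time translations, and a diagonal argument shows that it is closed under limits.

\begin{prop}\label{Pextract}
There is a nonzero $v\in\HH$ that satisfies \eqref{unif} for some $c\ge\sigma$ and $\delta>0$.
\end{prop}

\subsection{The minimal mass}
For $m,\tau>0$, let $\Sigma(m,\tau)$ be the supremum of $0$ and of the numbers
\[
\int_0^\tau\frac{J(v(t))}{M(v)}\dd t,\qquad v\in\HH,\quad0<M(v)\le m .
\]
It is subadditive in $\tau$, and $\Sigma(m,\tau)\le Cm^{2/(4-d)}\tau$ by \eqref{GN}. We can therefore define the \emph{maximal mean speed}
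\[
s(m)=\lim_{\tau\to\infty}\frac{\Sigma(m,\tau)}\tau=\inf_{\tau>0}\frac{\Sigma(m,\tau)}\tau,
\]
which is nondecreasing in $m$. Using \eqref{GN}, fix $m_0>0$ such that $J(v)\le\frac\sigma2M(v)$ whenever $M(v)\le m_0$.

\begin{lem}
There is a smallest $m_*>0$ such that $s(m_*)\ge\sigma$.
\end{lem}

\begin{proof}
We first show that $s(A^2)\ge\sigma$. Otherwise $\Sigma(A^2,\tau)\le\sigma\tau$ for some $\tau$. Choose $T_n\to\infty$ and $\ve_0>0$ with $\int_{x>\beta T_n}u^2(T_n)\ge\ve_0$. Put
\[
\rho_n=\frac{(\beta-\sigma)T_n}3,\qquad a_n=\chi\Big(\frac{x-\sigma t}{\rho_n}\Big),\qquad b_n=\chi'\Big(\frac{x-\sigma t}{\rho_n}\Big).
\]
The quantity $\int a_nu^2$ is $o(1)$ at $t=0$ and at least $\ve_0$ at $t=T_n$. By \eqref{kato},
\[
\frac1{T_n}\int_0^{T_n}\!\!\int b_n\big(j(u)-\sigma u^2\big)\ge\frac{(\beta-\sigma)\ve_0}3-o(1).
\]
The inner integral is bounded in $t$. So there are $t_n\to\infty$ for which its mean on $[t_n,t_n+\tau]$ stays above a positive constant. On the other hand, $x>\sigma t$ wherever $b_n>0$. Hence the limits to be tested in Lemma \ref{Lflux}, for $v_n=u(t_n+\cdot)$, are restrictions of elements of $\HH$. That lemma, with $\lambda=\sigma$, gives a contradiction.

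Now let $m_*=\inf\{m:s(m)\ge\sigma\}\ge m_0$. Suppose that $\Sigma(m_*,\tau)=\lambda\tau$ with $\lambda<\sigma$, for some $\tau$. For large $n$ there are $v_n\in\HH$ with $m_0\le M(v_n)\le m_*+1/n$ and
\[
\int_0^\tau J(v_n)\ge(\sigma-1/n)\tau M(v_n).
\]
All limits of their translates have mass at most $m_*$. This contradicts Lemma \ref{Lflux} with $b_n=1$.
\end{proof}

From now on, $c=s(m_*)\ge\sigma$. Let $\HH_*=\{v\in\HH:m_0\le M(v)\le m_*\}$. For $v\in\HH_*$, define
\[
D_v(t)=\int_0^t\Big(\frac{J(v)}{M(v)}-c\Big)\dd t' .
\]
These functions have a common Lipschitz constant $C_0$. Good times and slow intervals of $v$ are those of $D_v$.

\begin{lem}\label{LABC}
The following statements hold uniformly for $v\in\HH_*$ and $t\in\R$.
\begin{enumerate}
\item[(A)] For every $\eta>0$ and all large $\tau$, we have $D_v(t+\tau)-D_v(t)\le\eta\tau$.
\item[(B)] For every $\eta>0$ there are $\tau,\rho_0>0$ such that
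\[
\int_t^{t+\tau}\!\!\int b\big(j(v)-cv^2\big)\le\eta\tau
\]
for every $b:\R^{1+d}\to[0,1]$ with Lipschitz constant at most $1/\rho_0$.
\item[(C)] For every $\ve\in(0,m_*)$ there is $\eta(\ve)>0$ with this property. For each large $\tau$ there is $R$ such that, if $D_v(t+\tau)-D_v(t)\ge-\eta(\ve)\tau$, then $v(t)$ has mass at least $m_*-\ve$ in some ball of radius $R$.
\end{enumerate}
\end{lem}

\begin{proof}
By translation we may take $t=0$. Statement (A) follows from the definition of $c$.

For (B), put $\lambda=c+\eta/(2m_*)$ and choose $\tau$ with $\Sigma(m_*,\tau)\le\lambda\tau$. If no $\rho_0$ works, we obtain $v_n$ and $b_n$ that contradict Lemma \ref{Lflux}.

For (C), minimality gives $s(m_*-\ve)<c$. Choose $\eta=\eta(\ve)$ with $s(m_*-\ve)<c-2\eta$, and take $\tau$ so large that $\Sigma(m_*-\ve,\tau)\le(c-2\eta)\tau$. If no $R$ works, there are $v_n\in\HH_*$ with $D_{v_n}(\tau)\ge-\eta\tau$, all of whose translated limits have mass at most $m_*-\ve$. Lemma \ref{Lflux}, with $\lambda=c-2\eta$ and $b_n=1$, gives $\eta\tau m_0\le0$, which is absurd.
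\end{proof}

\subsection{A solution with maximal mean speed}

\begin{lem}\label{Lselect}
There are $v\in\HH$ and constants $K_k$ such that $M(v)=m_*$ and the time $0$ is $(2^{-k},K_k)$-good for every $k\ge1$. In particular, $D_v(t)=o(|t|)$ as $t\to\pm\infty$.
\end{lem}

\begin{proof}
Since $\Sigma(m_*,n)\ge cn$, for large $n$ there is $v_n\in\HH_*$ with $D_{v_n}(n)\ge-1$. Let $\tau_k$ be given by (A) with $\eta=4^{-k}/16$, and put $K_k=C_0\tau_k$. By Lemma \ref{Lcover}, the $(2^{-k},K_k)$-slow intervals of $v_n$ contained in $[0,n]$ cover a set of measure at most
\[
2^{-k}n/8+2^{k+1}(1+K_k).
\]
If $k_n\to\infty$ slowly enough, the sum of these bounds over $k\le k_n$ is less than $n/3$. So some $t_n\in[n/3,2n/3]$ belongs to none of these intervals for $k\le k_n$.

By (C), for every $\ve$ and all large $n$, the function $v_n(t_n)$ has mass at least $m_*-\ve$ in a ball of radius $R_\ve$. For $\ve<m_*/2$ these balls meet each other. After space translations and passing to a subsequence, $v_n(t_n+\cdot)$ therefore has a limit $v\in\HH$ with $M(v)=m_*=\lim M(v_n)$.

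By conservation of mass, the convergence is strong in $L^2$ at every time, and hence also in $L^3$. It follows that $J(v(t))\ge\limsup J(v_n(t_n+t))$. By Fatou's lemma, $0$ is $(2^{-k},K_k)$-good for $v$. The last assertion follows from this and (A).
\end{proof}

We fix this $v$ and write $D=D_v$.

\subsection{Exponential decay at good times}

\begin{lem}\label{Lgood}
There are $\eta_1,\delta>0$ such that, if $t_0$ is $(\eta_1,K)$-good, then for some $z(t_0)$,
\[
\int e^{\delta|z-z(t_0)|}v^2(t_0,z)\dd z\le C_K .
\]
Here $C_K$ does not depend on $t_0$.
\end{lem}

\begin{proof}
We check the hypotheses of Lemma \ref{Ldecay}, with $\beta=c/2$. Translate time so that $t_0=0$, and set
\[
\ve=\frac14\min\Big(\ve_{c/2},\frac{m_*}2\Big),\qquad\eta_1=\min\Big(\frac{\eta(\ve)}2,\frac{c\ve}{36m_*}\Big).
\]
For large $\tau=\tau(K)$ we have $D(\tau)-D(0)\ge-\eta(\ve)\tau$. By (C), after a space translation, $\int_{|z|>R}v^2(0)\le\ve$ with $R=R(K)$. By \eqref{speed}, there is $\Lambda=\Lambda(A,\ve)$ such that
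\begin{equation}\label{trans}
\int_{|y|>R+3+\Lambda|t|}v^2(t)\le2\ve\qquad(t\in\R).
\end{equation}

Let $t\ne0$, and let $\Delta_t$ be the interval with endpoints $0$ and $t$. Let $b:\R^{1+d}\to[0,1]$ have a small enough Lipschitz constant. We apply (B), with $\eta=c\ve/36$, to the weight $1-b$. Since $0$ is good,
\begin{equation}\label{lower}
\begin{aligned}
\int_{\Delta_t}\!\int b\big(j(v)-cv^2\big)&=\int_{\Delta_t}\!\int\big(j(v)-cv^2\big)-\int_{\Delta_t}\!\int(1-b)\big(j(v)-cv^2\big)\\
&\ge-m_*(\eta_1|t|+K)-\frac{c\ve}{36}|t|-C\;\ge\;-\frac{c\ve}{18}|t|-C_K .
\end{aligned}
\end{equation}
Put $\rho=c|t|/6+\rho_1$, with $\rho_1$ large. For $t'\in\Delta_t$, define
\[
a(t',z)=\chi\Big(\frac{x-ct'-R}\rho\Big)\ \text{ if }t<0,\qquad a(t',z)=\chi\Big(\frac{ct'-R-x}\rho\Big)\ \text{ if }t>0 .
\]
In both cases, \eqref{kato} and \eqref{lower}, with $b=\rho|\partial_xa|$, give
\[
\int a(t)v^2(t)\le\int a(0)v^2(0)+\frac1\rho\Big(\frac{c\ve}{18}|t|+C_K\Big)+\frac{C|t|}{\rho^3}\le2\ve,
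\]
provided $\rho_1=\rho_1(K)$ is large enough. Now $a(t)=1$ where $x\sgn t\le c|t|/2-R-3\rho_1$. Together with \eqref{trans}, this proves hypothesis (a), with $L=R+3\rho_1$.

For hypothesis (b), fix $\eta,\tau>0$. Since $D(t)=o(|t|)$, the inequality $D(t+\tau)-D(t)\ge-\eta\tau$ holds on a set of times that is unbounded above and below. So (b) follows from (C). Finally, $\delta$ does not depend on $K$, because $\Lambda$ does not.
\end{proof}

\subsection{End of proof of Proposition \ref{Pextract}}
Take $\tau$ from (A) with $\eta=\eta_1/4$, and put $K=C_0\tau$. Let $G$ be the set of $(\eta_1,K)$-good times. Its complement $O$ is open. We claim that the components of $O$ have uniformly bounded length.

Any compact interval in $O$ is contained in an interval $(a',b')\subset O$ that is a finite union of slow intervals. For such an interval, Lemma \ref{Lcover} gives
\begin{equation}\label{gap}
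\eta_1(b'-a')\le4\big(D(a')-D(b')+K\big).
\end{equation}
Since $D(t)=o(|t|)$, the set $O$ contains no half-line. So $G$ is unbounded above and below.

By Lemma \ref{Lselect}, every time $t$ is $(\eta_1,K(t))$-good, with $K(t)$ locally bounded. Lemma \ref{Lgood} then shows that Proposition \ref{Pvirial} applies. By \eqref{line},
\[
ct+D(t)=\frac{m_*}I\,t+O(1)\qquad(t\in G).
\]
As $D(t)=o(|t|)$, we deduce that $m_*/I=c$ and that \emph{$D$ is bounded on $G$}.

Let $(a,b)$ be a component of $O$, so that $a,b\in G$. Letting $a'\to a$ and $b'\to b$ in \eqref{gap}, we get $b-a\le C$. This proves the claim.

Consequently, all times are $(\eta_1,K')$-good for a single $K'$. We apply Lemma \ref{Lgood} again, and then Proposition \ref{Pvirial} with $G=\R$. This gives $z(t)=cte_1+O(1)$ on $\R$, and \eqref{unif} follows. \qed

\section{Proof of the main results}\label{S7}

\subsection{Proof of Theorem \ref{T2}}
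Assume that \eqref{decay} fails, and let $\sigma\in(0,\beta)$. By Propositions \ref{Pextract} and \ref{Prigid}, the set $\HH$ contains a soliton of speed $c_\sigma\ge\sigma$. In particular, $Q_{c_\sigma}$ is a limit in $L^2_{loc}$ of a sequence $u(t_n,\cdot+z_n)$, with $t_n\to\infty$ and $\liminf x_n/t_n\ge\sigma$.

The speeds $c_\sigma$ are bounded, because $M(Q_{c_\sigma})\le M(u_0)$. We let $\sigma\uparrow\beta$ along a sequence on which $c_\sigma\to c\ge\beta$, and we take a diagonal sequence. Since $u$ is bounded in $H^1$, convergence in $L^2_{loc}$ implies weak convergence in $H^1$. \qed

\subsection{Proof of Theorem \ref{T1}}
Assume (i). For $0<\beta<\limsup x(t)/t$, compactness shows that \eqref{decay} fails. By Theorem \ref{T2}, $u(t_n,\cdot+z_n)\rightharpoonup Q_c$ for some $c>0$. The limit is not zero, so $z_n-z(t_n)$ is bounded. By compactness, the convergence is then strong in $H^1$. Hence $M(u)=M(Q_c)$ and $E(u)=E(Q_c)$. By (Q2), each $u(t)$ is a translate of $Q_c$. Equation \eqref{ZK} reduces to $\partial_tu+c\,\partial_xu=0$, and $u$ is a soliton.

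\medskip

Assume (ii), and fix $t_0\in\R$. We apply Lemma \ref{Ldecay} to $u(t_0+\cdot,z(t_0)+\cdot)$. Hypothesis (b) is the compactness in $L^2$. Hypothesis (a) follows from compactness, the lower bound on $x(t)-x(s)$, and \eqref{speed}, with $L$ and $\Lambda$ independent of $t_0$. Thus $\int e^{\delta|z-z(t)|}u^2(t)$ is bounded on $\R$. Proposition \ref{Pvirial} gives $z(t)=cte_1+O(1)$, and necessarily $c\ge\beta$. We conclude by Proposition \ref{Prigid}. \qed

\subsection{Proof of the corollaries}
In Corollary \ref{C1}, the function $t\mapsto u(t,\cdot+tz_*/T)$ is continuous and periodic with values in $H^1$. So Theorem \ref{T1}(i) applies.

For Corollary \ref{C2}, suppose that \eqref{decay} fails. Theorem \ref{T2} gives $c\ge\beta$ such that $c^{(4-d)/2}M(Q)=M(Q_c)\le M(u_0)$. This contradicts the assumption on $\beta$. \qed

\end{document}
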